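# The Liouville graph distance converges to the Liouville quantum gravity metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ding and Dunlap proved that the Liouville graph distance, divided by its median, has subsequential limits in law. We prove that for every $\gamma\in(0,2)$ it converges almost surely, that the correct normalization is the pure power $\varepsilon^{1/d_\gamma}$, and that the limit is a deterministic multiple of the Liouville quantum gravity metric.

## 1. Introduction

Fix $\gamma\in(0,2)$. Let $h$ be a whole-plane Gaussian free field (GFF) with average zero on the unit circle. Let $\mu_h$ and $D_h$ be its $\gamma$-Liouville quantum gravity (LQG) measure and metric, and let $d=d_\gamma$ be the LQG dimension. The *Liouville graph distance* $N_h^\varepsilon(x,y)$ is the least number of open Euclidean discs of $\mu_h$-mass at most $\varepsilon$ whose union contains a path from $x$ to $y$.

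### Previous results

- Ding and Dunlap [DD] proved that the Liouville graph distance in a rectangle, divided by the median left–right distance, is tight. Its subsequential limits in law are bi-Hölder with respect to the Euclidean metric.
- Ding, Zeitouni and Zhang [DZZ] and Ding and Gwynne [DG1] proved that $N^\varepsilon_h(x,y)=\varepsilon^{-1/d+o(1)}$.
- The metric $D_h$ was constructed from a different approximation, Liouville first passage percolation, in [DDDF, DFGPS, GM2]. Devlin [De] proved that this approximation converges almost surely.

The uniqueness theorem of [GM2] does not apply to the limits in [DD], because they were not known to satisfy Weyl scaling. Their uniqueness is stated as an open problem in [DFGPS, Remark 1.4] and [DDG]. To my knowledge it has remained open.

### New results

**Theorem 1.** There is a deterministic $\kappa_*\in(0,\infty)$ such that, almost surely,
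$$\varepsilon^{1/d}N_h^\varepsilon\longrightarrow \kappa_* D_h\qquad(\varepsilon\downarrow0)$$
uniformly on compact subsets of $\mathbb C\times\mathbb C$.

We also treat the exact setting of [DD]. Let $\mathsf R$ be a closed rectangle, and let $h^*$ be a zero-boundary GFF on the rectangle $\mathsf R^*$ obtained by moving each side outward by $2\operatorname{diam}\mathsf R$. Let $\underline d_\delta(x,y)$ be the least number of closed discs needed to cover a path in $\mathsf R$ from $x$ to $y$. Here the discs must have centre in $\mathsf R$, radius less than $\operatorname{diam}\mathsf R$, and interior of $\mu_{h^*}$-mass less than $\delta$. Let $Q_\delta$ be a median of the left–right distance.

**Theorem 2.** Almost surely, the internal metric of $D_{h^*}$ on the interior of $\mathsf R$ extends to a continuous metric $D^{\mathsf R}$ on $\mathsf R$, and $\delta^{1/d}\underline d_\delta\to\kappa_*D^{\mathsf R}$ uniformly. The left–right distance of $D^{\mathsf R}$ has a unique median $\mathfrak m\in(0,\infty)$. Moreover,
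$$Q_\delta\sim\kappa_*\mathfrak m\,\delta^{-1/d},\qquad Q_\delta^{-1}\underline d_\delta\to\mathfrak m^{-1}D^{\mathsf R}\quad\text{uniformly, almost surely.}$$

Compared with the main theorem of [DD], this removes the subsequence, identifies the limit, gives almost sure convergence, and determines the asymptotics of the normalization. The proof does not use the tightness theorem of [DD].

### Method and credit

Sections 3 and 4 prove a finite-size criterion. It yields constants $0<\kappa_-\le\kappa_+<\infty$ such that $\varepsilon^{1/d}N^\varepsilon_h$ lies asymptotically between $\kappa_-D_h$ and $\kappa_+D_h$. We use the familiar "two separated bad boxes" renormalization from dependent percolation. To avoid the heavy tails of LQG diameters, we only ask connecting sets to *surround* their endpoints.

If $\kappa_-<\kappa_+$, the same criterion produces pairs of points with two different distance ratios (Section 5). A geodesic can be forced to pass near both pairs (Section 6). It then sees both ratios at a positive proportion of scales, which contradicts the differentiability of Lipschitz curves (Section 7).

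The use of optimal bi-Lipschitz constants, and of bump functions to attract geodesics, comes from [GM2]. Counting configurations that differ by a bump function is an idea from [DG2]. Lemma 9 uses the bridge decomposition of Hammersley and Welsh. Lemma 12 is a form of quantitative metric differentiation; compare [AS].

## 2. Preliminaries

Put $\xi=\gamma/d$ and $Q=2/\gamma+\gamma/2>2$. Write $B_r=B_r(0)$ and $\mathbb D=B_1$. A disc $v$ has centre $z_v$ and radius $r_v$, and $cv$ is the concentric disc of radius $cr_v$. The notation $O(s^{-\infty})$ means $O(s^{-m})$ for every $m$. Constants $C,c$ may change from line to line. Probability spaces are complete.

We use the Markov property of the GFF, the Cameron–Martin theorem, and the following published facts.

**(F1)** [DS, RV] The measure $\mu_h$ is nonatomic, has full support, and is locally determined by $h$. For continuous $f$ we have $\mu_{h+f}=e^{\gamma f}\mu_h$. The mass of a disc has moments of all orders in $(-\infty,4/\gamma^2)$.

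**(F2)** [DFGPS, GM2] The metric $D_h$ is a proper length metric inducing the Euclidean topology. For open $U$, the internal metric $D_h(\cdot,\cdot;U)$ is determined by $h|_U$. For continuous $f$ we have $D_{h+f}=e^{\xi f}\cdot D_h$, meaning that lengths are weighted by $e^{\xi f}$. The measure and metric of $h(z+r\cdot)+Q\log r$ are the pullbacks of $\mu_h$ and $D_h$. The geodesic from $0$ to $1$ is a.s. unique [MQ].

**(F3)** [DFGPS, Theorems 1.7–1.9] The metric $D_h$ is locally bi-Hölder with respect to the Euclidean metric, and $\mathbb E D_h(0,1)<\infty$. If $K_1,K_2$ are disjoint compact connected subsets of a domain $U$, neither a point, then $D_h(K_1,K_2;U)$ has all positive and negative moments.

**(F4)** [GM1, Lemma 3.1] There is $p_*<1$ with the following property. Let $x\in\mathbb C$ and $r_j=2\cdot32^{-j}$. Let $E_j$ be an event of probability at least $p_*$, determined by $h$ modulo constants on $\{r_j/18<|z-x|<3r_j/5\}$. Then the probability that fewer than half of $E_1,\dots,E_J$ occur is at most $Ce^{-10J}$, with $C$ universal.

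### Scaling

For a field $g$ and $s>0$, put $g^s=g+\xi^{-1}\log s$. Then $D_{g^s}=sD_g$ and $\mu_{g^s}=s^d\mu_g$. Call an open disc *admissible* for $g$ if its $\mu_g$-mass is at most 1, and write $N_g=N_g^1$. With $s=\varepsilon^{-1/d}$, the quantity in Theorem 1 is
$$X_s:=s^{-1}N_{h^s}.$$
We write $\mathbb P_s$ for the law of $g=h^s$.

For $v=B_r(z)$, with $g_r(z)$ the circle average, define
$$\sigma_v=r^{\xi Q}e^{\xi g_r(z)},\qquad \hat g_v=g(z+r\cdot)-g_r(z),\qquad g[v]=(\hat g_v)^{\sigma_v}.$$
By (F2), $g[v]$ describes the geometry of $g$ in coordinates where $v$ is the unit disc. We call $\sigma_v$ the *size* of $v$.

Under $\mathbb P_s$, the field $\hat g_v$ has the law of $h$. The covariance of $h$ in $\mathbb D$ is $-\log|x-y|$. So for $v\subset\mathbb D$, the restriction $\hat g_v|_{\mathbb D}$ is independent of $\sigma_v$, and
$$\mathbb E_s\sigma_v^q=s^q\,r_v^{\,q\xi Q-q^2\xi^2/2}.\tag{1}$$

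A *cell* is a disc $B_r(z)$ with $r=2^{-j}$, $j\ge0$, and $z\in(r/100)\mathbb Z^2$. Let $v_j(x)$ be a cell of radius $2^{-j}$ whose centre is nearest to $x$. Then $x\in\frac1{100}v_j(x)$.

Suppose that $E$ is determined by $g|_{B_{1/2}}$ and that $t\le s\le\lambda t$. The Cameron–Martin theorem, applied to a bump function in $\mathbb D$ equal to 1 on $B_{1/2}$, gives
$$\mathbb P_s[E]\le C_\lambda\,\mathbb P_t[E]^{1/2}.\tag{2}$$

### Decoupling

Let $U,U'$ be discs with disjoint closures in $\mathbb D$. For all $\theta>1$ close enough to 1, events $E,E'$ determined by $g|_U$ and $g|_{U'}$ satisfy
$$\mathbb P_s[E\cap E']\le(\mathbb P_s[E]\,\mathbb P_s[E'])^{\theta/2}.\tag{3}$$

To see this, take a cutoff in $C_c^\infty(\mathbb D)$ equal to 1 on $U$ and 0 on $U'$. By the Poincaré inequality, multiplication by it has finite norm $K$ on the Cameron–Martin space. By duality, $\operatorname{Var}Y\le K^2\operatorname{Var}(Y+Y')$ for linear functionals $Y$ of $h|_U$ and $Y'$ of $h|_{U'}$. So the two Gaussian spaces have correlation at most $\varrho=(1-K^{-2})^{1/2}<1$. Nelson's hypercontractive inequality [Ja, Chapter 5] gives $\mathbb E[FF']\le\|F\|_{1+\varrho}\|F'\|_{1+\varrho}$ for functions $F,F'$ of the two spaces. This proves (3).

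### Fixed parameters

Put $p=Q/\xi$. Fix $\theta\in(1,2)$ such that $Q^2(\theta-\theta^2/2)>2$ and such that (3) holds for all pairs of discs of radius $1/16$ with disjoint closures and centres in $\frac1{100}\mathbb Z^2\cap B_{1/2}$. There are finitely many such pairs.

By (1), any family of discs in $\mathbb D$ with dyadic radii, having $O(r^{-2})$ members of radius $r$, satisfies
$$\sum_v\mathbb E_s\sigma_v^q\le Cs^q\qquad\text{for }q\in\{p,\theta p\}.\tag{4}$$

Fix $\chi>0$ so small that:

- $\chi p<Q^2/2-2$;
- $\chi$ is a Hölder exponent in both directions in (F3);
- a.s. $\mu_h(v)\le C(h)r_v^\chi$ for all discs $v\subset B_{1/2}$.

The last condition can be met by Borel–Cantelli over cells. Indeed, $\mathbb E\mu_h(v)^q=Cr_v^{q\gamma Q-q^2\gamma^2/2}$, and the exponent exceeds 2 for $1<q<4/\gamma^2$.

## 3. A finite-size criterion

For a path $P$, let $\operatorname{len}(P)$ be its $D_g$-length. Let $n(P)$ be the least $m$ such that $P$ is a concatenation of $m$ paths, each contained in an admissible disc. Then $N_g(x,y)$ is the minimum of $n(P)$ over paths from $x$ to $y$. Under concatenation, $n$ is subadditive and $n-1$ is superadditive.

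Given $\kappa>0$, we treat two cases together:
$$(+)\quad \ell=\operatorname{len},\ \ \ell'=n/\kappa;\qquad\qquad(-)\quad \ell=(n-1)/\kappa,\ \ \ell'=\operatorname{len}.$$
In both cases $\ell$ is superadditive and $\ell'$ is subadditive.

A *network* is a finite family of paths with connected union. Its *cost* is the sum of their $\ell'$-values. Any two of its points are joined within it by a path whose $\ell'$-value is at most the cost.

The *fill* of a compact set $K$ is the complement of the unbounded component of $\mathbb C\setminus K$. It lies in the convex hull of $K$.

**Lemma 3.** Let $K_1,\dots,K_m$ be compact connected sets such that consecutive fills intersect. There is a subfamily with connected union such that each $\operatorname{fill}K_i$ lies in the fill of a member of the subfamily.

*Proof.* Two disjoint compact connected sets have disjoint or strictly nested fills. For each $i$, choose $K_{j(i)}$ whose fill contains that of $K_i$ and is maximal under inclusion. The fills of $K_{j(i)}$ and $K_{j(i+1)}$ intersect and are not strictly nested. So these two sets intersect. ∎

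For $\psi\ge1$ and $\omega>0$, let $G(\psi,\omega)=G^\pm_\kappa(\psi,\omega)$ be the event that:

- **(G1)** no admissible disc of radius $1/10$ meets $\overline B_{1/10}$;
- **(G2)** for every path $P\subset\overline B_{1/20}$, there is a network in $B_{1/10}$ of cost at most $\psi\ell(P)+\omega$ whose fill contains both endpoints of $P$.

On (G1), every admissible disc meeting $\overline B_{1/10}$ lies in $B_{1/3}$. So $G(\psi,\omega)$ is determined by $g|_{B_{1/2}}$. By (F1), condition (G1) fails with $\mathbb P_s$-probability $O(s^{-\infty})$.

Let $\operatorname{cr}(v)$ be the infimum of the $D_g$-lengths of paths in $\frac12v$ of Euclidean diameter at least $r_v/100$.

**Lemma 4.** Let $\lambda>1$, let $P$ be a path, and let $\mathcal W$ be a finite family of cells with $P\subset\bigcup_{w\in\mathcal W}\frac1{100}w$. Suppose that $g[w]\in G(\psi,\omega)$ and $\operatorname{cr}(w)\ge\lambda\omega$ for all $w\in\mathcal W$. Then there is a network $K\subset\bigcup\mathcal W$ of cost at most $\frac{\lambda}{\lambda-1}\psi\ell(P)+\omega$ such that:

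1. each endpoint of $P$ lies in $\operatorname{fill}K$ and within distance $\max_w r_w$ of $K$;
2. if $P$ is closed, then $\operatorname{fill}K$ contains every point outside $\bigcup\mathcal W$ about which $P$ has nonzero winding number;
3. every admissible disc meeting $K$ lies in a member of $\mathcal W$.

*Proof.* Choose $w_1$ with the starting point in $\frac1{100}w_1$. Follow $P$ until it reaches $\partial(\frac1{20}w_1)$ or ends, and repeat. This cuts $P$ into finitely many pieces $P_i$. By (G2) there are networks $K_i\subset\frac1{10}w_i$, of cost at most $\psi\ell(P_i)+\omega$, whose fills contain the endpoints of $P_i$.

Except for the last piece, these endpoints are at least $r_{w_i}/25$ apart. In case $(+)$ this gives $\ell(P_i)\ge\operatorname{cr}(w_i)$. In case $(-)$ it shows that $K_i$ costs at least $\operatorname{cr}(w_i)$. Either way $\psi\ell(P_i)+\omega\ge\lambda\omega$, and hence
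$$\psi\ell(P_i)+\omega\le\tfrac\lambda{\lambda-1}\psi\ell(P_i).$$
Lemma 3 and superadditivity now give $K$, the cost bound, and (1). Property (3) follows from (G1).

For (2), replace each $P_i$ by a path with the same endpoints in the path-connected set $\operatorname{fill}K_i\subset w_i$. This preserves winding numbers about points outside $\bigcup\mathcal W$. The new loop lies in $\operatorname{fill}K$, and so does every point it winds around. ∎

Put $\alpha=(1+\theta)/2$.

**Lemma 5 (renormalization step).** Let $m>30\theta p/(\theta-\alpha)$. The following holds for all large $\lambda$, uniformly in $\kappa>0$, $t\ge1$ and $\psi\in[1,2]$. If
$$\mathbb P_s[G(\psi,\lambda^{-2}t)^c]\le\lambda^{-m}\qquad\text{for all }s\in[t,\lambda t],$$
then
$$\mathbb P_s\big[G\big(\tfrac\lambda{\lambda-1}\psi,\lambda^5t\big)^c\big]\le\lambda^{-\alpha m}\qquad\text{for all }s\in[\lambda^{10}t,\lambda^{30}t].$$

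*Proof.* Fix $s\in[\lambda^{10}t,\lambda^{30}t]$. All cells in this proof lie in $\mathbb D$.

*Step 1: regularity.* Call a cell $v$ *regular* if:

- (a) $\lambda^{-1}\le\sigma_w/\sigma_v\le\lambda$ for every cell $w$ with $z_w\in\frac12v$ and $2^{-10}r_v\le r_w\le r_v/2$;
- (b) $\operatorname{cr}(v)\ge\sigma_v/\lambda$;
- (c) some loop in $\frac13v\setminus\frac14v$ winds around $z_v$ and has length at most $\lambda\sigma_v$.

Regularity depends only on $\hat g_v|_{\mathbb D}$, so it is independent of $\sigma_v$. It fails with probability $O(\lambda^{-\infty})$. For (a) this follows from Gaussian tails. For (b) and (c) it follows from (F3), applied to finitely many crossings.

Let $\Omega_1$ be the event that (G1) holds, that all cells of size at least $t$ are regular, and that all cells of radius at least $2^{-20}$ have size at least $s/\lambda$. By (4), the expected number of cells of size at least $t$ is at most $C\lambda^{30p}$. So there are a.s. finitely many of them, and $\mathbb P_s[\Omega_1^c]=O(\lambda^{-\infty})$.

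*Step 2: bad cells cluster.* A *window cell* is a cell with size in $[t,\lambda t]$. A window cell $v$ is *bad* if $g[v]\notin G(\psi,\lambda^{-2}t)$. Let $\Omega_2$ be the event that any two bad cells $v,v'$ centred in $B_{1/10}$ satisfy $|z_v-z_{v'}|<10(r_v+r_{v'})$.

Suppose that $v,v'$ violate this. Choose a cell $w$ with $r_w/4<|z_v-z_{v'}|\le r_w/2$, whose centre is nearest to the midpoint of $z_v$ and $z_{v'}$. Then $w\subset\mathbb D$. In the coordinates of $w$, the closures of $v$ and $v'$ lie in discs $U$ and $U'$ forming one of the pairs used to define $\theta$.

Condition on $\sigma_w$. By the hypothesis and (4), each of $U,U'$ contains the closure of a bad cell with probability at most $C\lambda^{-m}(\sigma_w/t)^p$. So (3) and (4) give
$$\mathbb P_s[\Omega_2^c]\le C\sum_w\lambda^{-m\theta}\,\mathbb E_s(\sigma_w/t)^{\theta p}\le C\lambda^{-m\theta+30\theta p}.$$
Thus $\Omega_1\cap\Omega_2$ has probability at least $1-\lambda^{-\alpha m}$ for large $\lambda$. We verify (G2) on this event.

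*Step 3: enclosing the bad cells.* For $x\in B_{1/10}$, the sizes of $v_j(x)$, $j\ge20$, start at $\lambda^9t$ or more and eventually fall below $t$. By (a), the first of these cells with size at most $\lambda t$ is a window cell.

If no bad cell is centred in $B_{1/10}$, put $O=\emptyset$. Otherwise let $v^*=B_{r^*}(z^*)$ be one of maximal radius. All of them lie in $21v^*$. Let $u$ be the smallest cell $v_j(z^*)$ with radius greater than $r^*$ and size greater than $\lambda^2t$. Then $r_u\le2^{-20}$, and (a) gives
$$\sigma_u\le\lambda^3t,\qquad r^*<2^{-10}r_u.$$
So all bad cells centred in $B_{1/10}$ lie in $\frac18u$. Let $O$ be the closure of $\frac18u$.

*Step 4: building the network.* Let $P\subset\overline B_{1/20}$ be a path. If $P$ avoids the interior of $O$, apply Lemma 4 with $\omega=\lambda^{-2}t$ and the window cells from Step 3. These cells are not bad, and they satisfy $\operatorname{cr}\ge\lambda\omega$ by (b). We get a suitable network of cost at most $\frac\lambda{\lambda-1}\psi\ell(P)+\omega$.

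Otherwise, do this for the parts of $P$ before its first visit to $O$ and after its last visit, when these parts are present. It remains to find a network whose fill contains $O$. Take the loop from (c) for $u$, which has length at most $\lambda^4t$.

In case $(-)$ this loop is the required network. In case $(+)$, for each $x$ on the loop, the cell $v_j(x)$ of radius $2^{-10}r_u$ has size greater than $\lambda t$, by (a). So some smaller $v_{j'}(x)$ is a window cell. It misses $O$, and is therefore not bad. Lemma 4(2) gives a network of cost at most $4\lambda^4t+\omega$ whose fill contains $O$.

Glue the at most three networks by Lemma 3. The total additive error is at most $4\lambda^4t+3\omega\le\lambda^5t$. ∎

Put $\nu=(\alpha-1)/(10\alpha^2)$, fix $A>d/\chi$, and put $M=4A+4$. Call $\kappa$ *$\pm$-valid* if
$$\mathbb P_s[G^\pm_\kappa(1,s^{1-\nu})^c]=O(s^{-M})\qquad(s\to\infty).$$

**Proposition 6 (finite-size criterion).** For each $\zeta\in(0,1)$ there is $\eta\in(0,1)$ such that, for all $\kappa>0$:

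- if $\mathbb P_t[G^+_\kappa(1,\eta t)]\ge1-\eta$ for some $t\ge1$, then $(1+\zeta)\kappa$ is $+$-valid;
- if $\mathbb P_t[G^-_\kappa(1,\eta t)]\ge1-\eta$ for some $t\ge1$, then $\kappa/(1+\zeta)$ is $-$-valid.

Moreover, valid constants exist for both signs.

*Proof.* Take $m\ge M/\nu$ as in Lemma 5. Put $\lambda_j=\lambda_0^{\alpha^j}$, with $\lambda_0$ so large that Lemma 5 applies and $\prod_j\frac{\lambda_j}{\lambda_j-1}\le1+\zeta$. Put $t_0=t$ and $t_{j+1}=\lambda_j^{10}t_j$. By (2), if $\eta$ is small in terms of $\lambda_0$ and $m$, then the hypothesis of Lemma 5 holds for $(\lambda_0,t_0)$ with $\psi=1$.

We have
$$\lambda_j^5t_j\le\lambda_{j+1}^{-2}t_{j+1},\qquad \lambda_{j+1}t_{j+1}\le t_{j+2}\le\lambda_j^{30}t_j.$$
So the lemma can be iterated. For $s\in[t_{j+1},t_{j+2}]$ it gives
$$\mathbb P_s[G(1+\zeta,\lambda_j^{-5}s)^c]\le\lambda_j^{-m}.$$
Since $t_{j+2}$ is a constant multiple of $\lambda_j^{1/\nu}$, we have $\lambda_j\ge cs^\nu$. Absorbing the factor $1+\zeta$ into $\kappa$ proves both implications.

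For existence, take $\zeta=1/2$. As $t\to\infty$, the largest radius of an $h^t$-admissible disc meeting $\overline B_{1/10}$ tends to zero. So for large $t$, the following has $\mathbb P_t$-probability at least $1-\eta/2$: condition (G1) holds, and any two points of $\overline B_{1/20}$ in a common admissible disc are joined in $B_{1/10}$ by a path of length at most $\eta t$. This event implies $G^-_\kappa(1,\eta t)$ with $\kappa=1/(\eta t)$.

For the same $t$, the values of $n$ on line segments in $\overline B_{1/20}$ are a.s. bounded. So $\mathbb P_t[G_\kappa^+(1,\eta t)]\ge1-\eta$ for large $\kappa$. ∎

## 4. Almost sure two-sided bounds

For $\vartheta\in(0,1/2)$, let $W_\vartheta(x,y)$ be the union over $w\in[x,y]$ of the closed discs with centre $w$ and radius $\vartheta\operatorname{dist}(w,\{x,y\})$.

**Lemma 7.** Fix $\vartheta$. Almost surely, for each $R$ there is $C$ such that, for all large $s$, any $x,y\in B_R$ lie in a connected union of at most $C(s|x-y|^\chi+s^{4/5})$ discs that are $h^s$-admissible and centred in $W_\vartheta(x,y)$.

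*Proof.* The assertion is unaffected by adding a constant to $h$. By scaling and monotonicity, it suffices to treat $R=1/4$ and integer $s$.

Let $S(g)$ be the least number of admissible discs in $\mathbb D$ that cover a compact connected set whose fill contains $B_{1/8}$. Then $S(g^s)$ is nondecreasing in $s$.

Fix a $+$-valid $\kappa$, and let $g=h^s$. By (1) and (F3), outside an event of probability $O(s^{-M})$, every cell $w\subset\mathbb D$ of radius $2^{-10}$ satisfies
$$g[w]\in G^+_\kappa(1,s^{1-\nu/2}),\qquad\operatorname{cr}(w)\ge2s^{1-\nu/2}.$$
Apply Lemma 4 to a nearly shortest loop around $B_{1/3}\setminus B_{1/4}$. This gives
$$\mathbb P[S(h^s)>sY]=O(s^{-M}),\tag{5}$$
where $Y=Y(h|_{\mathbb D})$ is a constant multiple of one plus the infimal $D_h$-length of such a loop. By (F3), $Y$ has all moments.

For a cell $v\subset\mathbb D$, put $Y_v=Y(\hat h_v)$ and $\sigma_v=\sigma_v(h)$. Condition on $\sigma_v$ and apply (5) to $\hat h_v$ with parameter $\max(s\sigma_v,\sqrt s)$. There are $O(s^{2A})$ cells of radius at least $s^{-A}$, and $2A-M/2=-2$. So a.s., for all large $s$, all these cells satisfy
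$$S(h^s[v])\le(s\sigma_v+\sqrt s)Y_v.$$
By (1) and the choice of $\chi$, the sum $\sum_v(r_v^{-\chi}\sigma_vY_v)^p$ has finite mean. Also $Y_v\le Cr_v^{-1/(4A)}$ for all $v$, by Borel–Cantelli. Therefore, with a random $C$,
$$S(h^s[v])\le C(sr_v^\chi+s^{3/4})\qquad\text{whenever } r_v\ge s^{-A}.\tag{6}$$

Put $\rho=4s^{-A}/\vartheta$. Since $A\chi>d$, all discs of radius $3\rho$ in $B_{1/2}$ are admissible for large $s$. So we may assume $|x-y|>2\rho$. Let $x',y'\in[x,y]$ be at distance $\rho$ from $x$ and $y$ respectively.

For $w\in[x',y']$, take the cell $v_j(w)$ whose radius lies between $\frac\vartheta4$ and $\frac\vartheta2$ times $\operatorname{dist}(w,\{x,y\})$. These cells lie in $W_\vartheta(x,y)$. Select boundedly many of each radius so that their discs $\frac18v$ form a chain from $x'$ to $y'$.

By (6) and Lemma 3, there is a compact connected $K$ with $x',y'\in\operatorname{fill}K$. It is covered by $C(s|x-y|^\chi+s^{3/4}\log s)$ admissible discs inside the selected cells. Neither $x$ nor $y$ is in the convex hull of $K$, so $K$ meets both $[x,x']$ and $[y,y']$. Adding $B_{3\rho}(x)$ and $B_{3\rho}(y)$ finishes the proof. ∎

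By Lemma 7 and the triangle inequality, a.s. every sequence $s\to\infty$ has a subsequence along which $X_s$ converges locally uniformly to a continuous pseudometric.

Let $\kappa_+<\infty$ be the infimum of the $+$-valid constants, and let $\kappa_->0$ be the supremum of the $-$-valid constants.

**Proposition 8.** Almost surely, locally uniformly as $s\to\infty$,
$$\kappa_-D_h-o(1)\le X_s\le\kappa_+D_h+o(1).\tag{7}$$
In particular, $0<\kappa_-\le\kappa_+<\infty$.

*Proof.* Let $\kappa$ be valid. Apply Borel–Cantelli along integers and compare $s$ with $\lfloor s\rfloor$ and $\lceil s\rceil$. This shows that a.s. $h^s\in G(1+o(1),o(s))$ as $s\to\infty$ through the reals. That statement is unaffected by adding a constant to $h$, so it also holds for $h^s[w]$, for every cell $w$ in the plane.

For a fixed cell, $\operatorname{cr}(w)$ is a positive multiple of $s$. So for fixed $R$ and dyadic $r$, Lemma 4 has the following consequence. Every path $P\subset\overline B_R$ admits a network of cost at most $(1+o(1))\ell(P)+o(s)$ that comes within distance $r$ of both endpoints. The errors are uniform in $P$.

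In case $(+)$, take $P$ to be a $D_h$-geodesic from $x$ to $y$. Lemma 7 gives $\limsup X_s(x,y)\le\kappa D_h(x,y)+Cr^\chi$.

In case $(-)$, take a path attaining $N_{h^s}(x,y)$, stopped if it reaches $\partial B_R$. This gives
$$\liminf X_s(x,y)\ge\kappa\min\{D_h(x,y),D_h(x,\partial B_R)\}-C_Rr^\chi.$$

Let $r\to0$, then $R\to\infty$, and then $\kappa\to\kappa_\pm$. The bounds hold for all $x,y$ simultaneously. They are locally uniform by the compactness noted above. ∎

To prove Theorem 1, it remains to show that $\kappa_-=\kappa_+$. **In Sections 5–7 we suppose otherwise, and fix $\kappa_-<a<b<\kappa_+$.**

## 5. Witnesses for the two ratios

From now on, take $\kappa=b$ in case $(+)$ and $\kappa=a$ in case $(-)$. Proposition 6, with $\zeta$ small, gives $\eta>0$ such that in both cases
$$\mathbb P_s[G(1,\eta s)^c]\ge\eta\qquad\text{for every }s\ge1.\tag{8}$$

A path from $u$ to $u'$ is a *$\rho$-bridge* if, for one of the two coordinates, the values at $u$ and $u'$ differ by at least $\rho$ and all values along the path lie between them. Write $\ell'(x,F)$ for the infimum of $\ell'$ over paths from $x$ to $F$.

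Let $\mathcal W^\pm_\rho$ be the event that (G1) holds and that $\overline B_{1/20}$ contains a $\rho$-bridge $P$, from $u$ to $u'$, with
$$\ell'(u,\{u'\}\cup\partial B_{1/10})\ge\ell(P).$$
This event is determined by $g|_{B_{1/2}}$. We call $P$ a *witness*. A witness satisfies
$$(+)\quad N_g(u,u')\ge b\operatorname{len}(P);\qquad\qquad(-)\quad n(P)\le1+aD_g(u,u').\tag{9}$$

**Lemma 9.** There is $\rho>0$ such that $\mathbb P_s[\mathcal W_\rho^\pm]\ge\eta/2$ for all large $s$.

*Proof.* Fix $h$ satisfying (7), and let $g=h^s$ with $s$ large. Then (G1) holds. The constants below depend on $h$ but not on $s$.

By (7) there is $\rho_1>0$ such that
$$\ell'(x,y)<\ell'(x,\partial B_{1/10})\qquad\text{for }x,y\in\overline B_{1/20},\ |x-y|\le2\rho_1.\tag{10}$$
Nearly optimal paths between such points stay in $B_{1/10}$. So any two points of $\overline B_{1/20}$ are joined in $B_{1/10}$ at cost at most $C_1s$. It therefore suffices to check (G2) for paths with $\ell(P)\le C_1s$.

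Cut such a path each time it reaches distance $\rho_1$ from the previous cut point. By (7) and superadditivity, the number of pieces is at most a constant $J$.

Decompose each piece as follows. Cut at a time when the real part is maximal. Going forward, cut at a minimum over the remaining times, then at a maximum over the remaining times, and so on. Stop when the remainder has oscillation less than $\rho$. By uniform continuity, this takes finitely many steps. Do the same going backward. Then apply the procedure to both remainders, using the imaginary part.

Each piece is now a concatenation of $\rho$-bridges and at most four paths of diameter at most $2\rho$. By (7), if $\rho=\rho(h)$ is small, the endpoints of each of these small paths can be joined in $B_{1/10}$ at cost at most $\eta s/(4J)$.

If no bridge is a witness, then by (10) the endpoints of each bridge $P'$ can be joined in $B_{1/10}$ at cost less than $\ell(P')$. Summing these costs verifies (G2) with $\psi=1$ and $\omega=\eta s$.

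So for small $\rho$ and large $s$, depending on $h$, the failure of $G(1,\eta s)$ implies $\mathcal W_\rho^\pm$. The lemma follows from (8). ∎

Fix this $\rho$, and put
$$\mathbb A_1=\{\tfrac14<|z|<\tfrac12\}\ \subset\ \mathbb A_0=\{\tfrac15\le|z|\le\tfrac34\}\ \subset\ \mathbb A=\{\tfrac18<|z|<\tfrac78\}.$$

**Lemma 10.** For each $q>0$ there is a finite family $\mathcal U$ of discs with disjoint closures in $\mathbb A_1$ such that the following holds for all large $s$. With $\mathbb P_s$-probability at least $1-q$, there are distinct $v_1,v_2\in\mathcal U$ with $g[v_1]\in\mathcal W^+_\rho$ and $g[v_2]\in\mathcal W^-_\rho$.

*Proof.* Write $h|_{\mathbb D}=h^\circ+\mathfrak h$, where $h^\circ$ is a zero-boundary GFF and $\mathfrak h$ is an independent harmonic function. Choose $H$ such that
$$\mathbb P\big[\sup\nolimits_{B_{3/4}}|\mathfrak h|>H\big]\le\min(\eta/4,q/8).$$
Call a harmonic function *moderate* if it is bounded by $H$ on $B_{3/4}$.

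By Lemma 9, for each sign and each large $\sigma$, some moderate $f$ satisfies $\mathbb P[(h^\circ+f)^\sigma\in\mathcal W_\rho^\pm]\ge\eta/4$. The difference of two moderate functions, multiplied by a cutoff equal to 1 on $B_{1/2}$ and supported in $B_{2/3}$, has Dirichlet norm at most $C(H)$. By Cameron–Martin, this probability is therefore at least some $p_0>0$ for every moderate $f$ and every large $\sigma$.

Take $2J$ discs with disjoint closures in $\mathbb A_1$, and assign $J$ of them to each sign. Given the field outside them, their sizes and harmonic parts are determined and their zero-boundary parts are independent.

By Markov's inequality, with probability at least $1-q/2$, at least half the discs of each group have a moderate harmonic part. Choose $J$ with $2(1-p_0)^{J/2}\le q/4$. Since all the sizes tend to infinity with $s$, the lemma follows. ∎

A *configuration* consists of two disjoint nondegenerate closed rectangles $R_1,R_2\subset\mathbb A_1$, with two distinct *marked points* $u_i,u_i'\in\partial R_i$ for each $i$.

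A bridge in $\overline B_{1/20}$ lies in the rectangle cut from $[-\frac1{20},\frac1{20}]^2$ by its strip, and its endpoints lie on opposite sides. So the witnesses in Lemma 10 determine a configuration. It belongs to a compact set $\Pi$ of configurations that depends only on $\mathcal U$ and $\rho$.

## 6. Forcing a geodesic through a configuration

This section is deterministic. Geodesics are parametrized by length. Call a proper length metric $D$ on $\mathbb C$, inducing the Euclidean topology, *$\Lambda$-tame* if
$$D(w,w';\mathbb A)\le\Lambda|w-w'|^\chi,\qquad D(w,\partial B_t(w))\ge\Lambda^{-1}t^{1/\chi}$$
for all $w,w'\in\mathbb A_0$ and $0<t\le1/20$. Put $\beta_0=\Lambda^{-1}20^{-1/\chi}$.

**Lemma 11.** Given $\Lambda$, a compact set $\Pi$ of configurations, and $\tau>0$, there are $c_0\in(0,1/20)$, $k>1$, and a finite family $\Phi$ of smooth functions $\mathbb C\to[0,1]$ supported in $\{1/5<|z|<3/5\}$ with the following property.

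Let $D$ be $\Lambda$-tame, and suppose that a $D$-geodesic between $z_0,z_1\notin\mathbb D$ meets $B_{1/4}$. For each configuration in $\Pi$ there is $\phi\in\Phi$, equal to 1 on the $c_0$-neighbourhood of $R_1\cup R_2$, such that every geodesic $\Gamma'$ of $D'=k^{-\phi}\cdot D$ from $z_0$ to $z_1$ has a segment $\Gamma'(I)\subset B_{2/3}$ satisfying:

1. $\operatorname{diam}\Gamma'(I)\ge c_0$, $\ |I|\le\beta_0/3$, and $D'(\Gamma'(I),\partial\mathbb D)\ge\beta_0$;
2. each marked point is within $D'$-distance $\tau/k$ of $\Gamma'(I)$.

*Proof.* Let $x,y\in\partial B_{1/2}$ be points of $\overline B_{1/2}$ that are $D$-nearest to $z_0,z_1$. Put $L_0=D(z_0,x)+D(z_1,y)$. The geodesic crosses $\mathbb A_1$ twice, so
$$D(z_0,z_1)\ge L_0+2\beta_0.\tag{11}$$
Hence $D(x,y)\ge2\beta_0$, which bounds $|x-y|$ from below.

The data $(x,y,\text{configuration})$ therefore range over a compact set. It suffices to prove the lemma for all data near a fixed datum and for all sufficiently large $k$, with the neighbourhood independent of $k$. Denote the fixed datum by $(x^0,y^0,R_i,u_i,u_i')$. All constants below are uniform over tame metrics.

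*Step 1: the tube.* Choose three disjoint simple polygonal arcs, joining $x^0$ to $u_1$, $u_1'$ to $u_2$, and $u_2'$ to $y^0$, with interiors in $\mathbb A_1\setminus(R_1\cup R_2)$. They exist because each of the first two joins different boundary components, and so does not disconnect the domain.

Let $Z_0$ be the union of the arcs and the rectangles. For each marked point $w$, we have $Z_0=Z_w^-\cup Z_w^+$, where the two sets are compact, meet only at $w$, and contain $x^0$ and $y^0$ respectively.

Choose $\delta_1$ so that the four discs $\overline B_{\delta_1}(w)$ are disjoint and lie in $\mathbb A_1$. We also require that the disc about $w'\ne w$ misses whichever of $Z_w^\pm$ does not contain $w'$. By tameness, there are $\tau_1\le\tau/3$ and $\delta_2>0$ such that
$$B_{\delta_2}(w)\subset\mathcal B_w:=\{z:D(w,z)\le\tau_1\}\subset B_{\delta_1}(w).$$

For each sign, take the union of $Z_w^\pm\setminus B_{\delta_2/2}(w)$ with the discs $\overline B_{\delta_1}(w')$ about the other marked points in $Z^\pm_w$. These two compact sets are disjoint and do not depend on $D$. For some $\delta_3,\beta_1>0$, their closed $\delta_3$-neighbourhoods $Y_w^\pm$ satisfy
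$$D(Y_w^-,Y_w^+)\ge\beta_1.\tag{12}$$

Let $\delta$ be small, with $2\delta\le\min(\delta_3,\delta_2/2)$. Let $Z$ be the union of the closed $\delta$-neighbourhood of $Z_0$ and the four balls $\mathcal B_w$. Given $k$, choose $\delta'<\delta$ with
$$\Lambda(\delta')^\chi\le\tau_1/k.$$
Let $T$ and $T_w$ be the open $\delta'$-neighbourhoods of $Z$ and $\mathcal B_w$. For each $w$,
$$T\subset Y_w^-\cup T_w\cup Y_w^+.\tag{13}$$
Choose $\phi$ equal to 1 on $Z$ and supported in $T$. Taking it to be a mollified indicator of a union of fine grid squares, we can choose it from a finite family depending only on $\delta'$.

*Step 2: the new geodesic traverses the tube.* Consider data within distance $\delta/2$ of the fixed datum. Then $\phi=1$ on the $\delta/2$-neighbourhood of their rectangles.

By tameness, geodesics between sufficiently close points of $\mathbb A_0$ have diameter less than $\delta/2$. Chaining boundedly many of them joins $x$ to $y$ inside $Z$ with $D$-length at most $C(\delta)$. Hence
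$$D'(z_0,z_1)\le L_0+C(\delta)/k.$$
Put $\epsilon=C(\delta)/k+2\Lambda(2\delta)^\chi$. It can be made arbitrarily small by choosing $\delta$ small and then $k$ large. We require $\epsilon<\min(\beta_0/3,\beta_1)$.

By (11), $\Gamma'$ meets $\overline T$. Let $I$ run from its first visit $x'$ to its last visit $y'$. Outside $I$, the $D$-lengths and $D'$-lengths agree. Since $\overline T\subset\overline B_{1/2+2\delta}$, we have $D(z_0,x')\ge D(z_0,x)-\Lambda(2\delta)^\chi$, and similarly for $y'$. Consequently
$$|I|\le\epsilon,\qquad D(z_0,x')\le D(z_0,x)+\epsilon,\qquad D(z_1,y')\le D(z_1,y)+\epsilon.\tag{14}$$

So each of $x',y'$ is either outside $B_{1/2}$ or within $D$-distance $\epsilon$ of $\partial B_{1/2}$. Both lie in $\overline T$, and $Z_0\cup\bigcup_w\overline B_{\delta_1}(w)$ meets $\partial B_{1/2}$ only at $x^0$ and $y^0$. Thus, as $\delta,\epsilon\to0$, each of $x',y'$ becomes uniformly close to $\{x^0,y^0\}$.

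By (11) and (14), $D(x',y')\ge\beta_0$, so they are not close to the same point. Hence, for every $w$, one of them lies in $Y_w^-$ and the other in $Y_w^+$. This also bounds $\operatorname{diam}\Gamma'(I)$ from below.

Crossing either $B_{2/3}\setminus B_{3/5}$ or $\mathbb D\setminus B_{2/3}$ takes $D'$-length at least $\beta_0$. So $\Gamma'(I)\subset B_{2/3}$, and property (1) holds.

*Step 3: it passes near the marked points.* Suppose that $\Gamma'(I)$ avoids $T_w$. By (13), it contains a passage between $Y_w^-$ and $Y_w^+$ on which $\phi=0$. Then (12) gives $|I|\ge\beta_1>\epsilon$, a contradiction. So $\Gamma'(I)$ meets $T_w$.

Every point of $T_w$ is within $D$-distance $\tau_1/k$ of $\mathcal B_w$, and $D'\le D$. Every point of $\mathcal B_w$ is within $D'$-distance $\tau_1/k$ of $w$, because its $D$-geodesic to $w$ stays in $\mathcal B_w$, where $\phi=1$. The corresponding marked point of the nearby datum also lies in $\mathcal B_w$. So it is within $D'$-distance $3\tau_1/k\le\tau/k$ of $\Gamma'(I)$. ∎

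## 7. Proof of Theorem 1

### A differentiation lemma

**Lemma 12.** Let $\varrho$ be a pseudometric on $[0,L]$ with $\varrho(t,t')\le\kappa|t-t'|$. Define the *slope* of $[t,t']$ by $\operatorname{sl}[t,t']=\varrho(t,t')/(t'-t)$. Fix $\delta>0$. For $i\in\mathbb Z$, let $F_i$ be the union of all intervals of length at most $2^i$ that contain two subintervals of length at least $\delta2^i$ whose slopes differ by at least $\delta$. Then
$$\sum_i|F_i|\le C(\delta,\kappa)L.$$

*Proof.* Extend $\varrho$ to $\mathbb R$ by projecting onto $[0,L]$. Put $\mathcal E(l)=\int_{\mathbb R}\operatorname{sl}[t,t+l]^2\,dt$. Then $0\le\mathcal E(l)\le\kappa^2L$.

Choose $H=2^m$ with $2\kappa/H\le\delta^2/16$. Divide $J=[t-2^i,t+2^i]$ into $H$ equal intervals $J_j$. By the triangle inequality, their mean slope is at least $\operatorname{sl}J$. Hence
$$\Delta_i(t):=\frac1H\sum_j(\operatorname{sl}J_j)^2-(\operatorname{sl}J)^2\ \ge\ \frac1H\sum_j(\operatorname{sl}J_j-\operatorname{sl}J)^2.$$
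Telescoping gives
$$\sum_i\int\Delta_i=\sum_i\big(\mathcal E(2^{i+1-m})-\mathcal E(2^{i+1})\big)\le m\kappa^2L.$$

Put $\epsilon=\sqrt{\Delta_i(t)}+2\kappa/H$. For $[x,y]\subset J$, the triangle inequality and Cauchy–Schwarz give
$$\varrho(x,y)\le(y-x)\operatorname{sl}J+\epsilon|J|.$$
Applying this to the two complementary intervals gives $\varrho(x,y)\ge(y-x)\operatorname{sl}J-2\epsilon|J|$.

So every subinterval of $J$ of length at least $\delta2^i$ has slope within $4\epsilon/\delta$ of $\operatorname{sl}J$. If $t\in F_i$, this forces $\epsilon\ge\delta^2/8$, and hence $\Delta_i(t)\ge\delta^4/256$. The lemma follows. ∎

### Parameters and events

Choose parameters in the following order.

1. Put $q=(1-p_*)/12$, with $p_*$ from (F4).
2. By (F3), choose $\Lambda$ so that $D_h$ is $\Lambda$-tame with probability at least $1-q$.
3. Take $\mathcal U$ and $\Pi$ from Section 5. Choose $\beta>0$ so that $D(u_i,u_i')\ge\beta$ for all tame $D$ and all configurations in $\Pi$.
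4. Choose $\epsilon_0\in(0,1/4)$ with
$$\frac{b-2\kappa_+\epsilon_0}{1+2\epsilon_0}-\frac{a+2\kappa_+\epsilon_0}{1-2\epsilon_0}\ge\frac{b-a}2.\tag{15}$$
5. Apply Lemma 11 with $\tau=\epsilon_0\beta$ to get $c_0,k,\Phi$.
6. Choose $\Lambda'$ so that $\max_{\phi\in\Phi}|(h,\phi)_\nabla|\le\Lambda'$ with probability at least $1-q$.

Let $E(s)$ be the set of fields $g$ such that:

- $D_g$ is $\Lambda$-tame;
- $\max_{\phi\in\Phi}|(g,\phi)_\nabla|\le\Lambda'$;
- $g^{s/k}$ has two witnesses as in Lemma 10;
- every $g^{s/k}$-admissible disc meeting $\mathbb A_1$ has diameter less than $c_0$.

This event is determined by $g|_{\mathbb A}$, and $\mathbb P[h\in E(s)]\ge1-4q$ for large $s$.

From now on, $\sigma_v=\sigma_v(h)$, and $\Gamma:[0,L]\to\mathbb C$ is the $D_h$-geodesic from 0 to 1. For a cell $v\subset\mathbb D\setminus\{0\}$, put
$$A_v(s)=\{\hat h_v\in E(s\sigma_v)\}\cap\{\Gamma\text{ meets }\tfrac14v\}.$$
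Let $H_v(s)$ be the event that there are a closed interval $I\subset[0,L]$ and points $u_1,u_1',u_2,u_2'\in\overline v$ such that:

- **(H1)** $\Gamma(I)\subset\overline{\frac23v}$, $\ \operatorname{diam}\Gamma(I)\ge c_0r_v$, $\ |I|\le\beta_0\sigma_v/3$, and $D_h(\Gamma(I),\partial v)\ge\beta_0\sigma_v$;
- **(H2)** $D_h(u_i,u_i')\ge\beta\sigma_v/k$ for $i=1,2$, and all four points are within $D_h$-distance $\tau\sigma_v/k$ of $\Gamma(I)$;
- **(H3)** $X_s(u_1,u_1')\ge bD_h(u_1,u_1')$ and $X_s(u_2,u_2')\le aD_h(u_2,u_2')+1/s$.

### Step 1: subtracting a bump turns $A_v$ into $H_v$

We claim that, with $C$ independent of $v$ and $s$,
$$\mathbb E[\sigma_v1_{A_v(s)}]\le C\,\mathbb E[\sigma_v1_{H_v(s)}].\tag{16}$$

On $A_v(s)$, the field $h^{s/k}$ has two witnesses $P_1,P_2$ in $v$. Apply Lemma 11 to $D_{\hat h_v}$ and their configuration, obtaining $\phi$. Put
$$f=\xi^{-1}(\log k)\,\phi\big((\cdot-z_v)/r_v\big),\qquad h'=h-f.$$
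The size $\sigma_v$ is unchanged. By Lemma 11 and the inequality $D_{h'}\ge D_h/k$, the field $h'$ satisfies (H1) and (H2).

We have $(h')^s\ge h^{s/k}$ everywhere, with equality within distance $c_0r_v$ of the witnesses. Every $h^{s/k}$-admissible disc meeting $P_2$ lies in this neighbourhood. So (9) gives
$$N_{(h')^s}(u_1,u_1')\ge N_{h^{s/k}}(u_1,u_1')\ge b\operatorname{len}_{h^{s/k}}(P_1)\ge bsD_{h'}(u_1,u_1'),$$
$$N_{(h')^s}(u_2,u_2')\le n_{h^{s/k}}(P_2)\le1+aD_{h^{s/k}}(u_2,u_2')\le1+asD_{h'}(u_2,u_2').$$
Thus $h'\in H_v(s)$.

For each of the finitely many deterministic choices of $f$, the law of $h-f$ has density $\exp(-(\cdot,f)_\nabla-\frac12\|f\|_\nabla^2)$ with respect to the law of $h$. The Dirichlet inner product is scale invariant. So on $A_v(s)$, this density evaluated at $h'$ is bounded by a constant. Summing over $\Phi$ proves (16).

### Step 2: the events $H_v$ have bounded total weight

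Let $\mathcal F$ be any finite family of cells in $\mathbb D\setminus\{0\}$. We claim that a.s.
$$\limsup_{s\to\infty}\sum_{v\in\mathcal F}\sigma_v1_{H_v(s)}\le CL,\tag{17}$$
where $C$ is deterministic and independent of $\mathcal F$.

Fix $h$ and a sequence attaining the limsup. Pass to a subsequence along which the set $\mathcal F'$ of cells satisfying $H_v(s)$ is constant, their intervals and points converge, and $X_s$ converges locally uniformly to some $\widetilde D$. By (7), $\widetilde D\le\kappa_+D_h$. The limiting intervals $I_v$ and points satisfy (H1)–(H3), with $\widetilde D$ in place of $X_s$ and without the term $1/s$.

Put $\varrho(t,t')=\widetilde D(\Gamma(t),\Gamma(t'))$. By (H2), (H3) and (15), each $I_v$ contains two intervals of length at least $\beta\sigma_v/(2k)$ whose slopes differ by at least $(b-a)/2$. Define $i(v)$ by
$$2^{i(v)-1}<\beta_0\sigma_v/3\le2^{i(v)}.$$
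Then $I_v\subset F_{i(v)}$ in Lemma 12, for a fixed $\delta>0$.

The intervals with a given value of $i(v)$ have bounded overlap. Indeed, suppose that $i(v)=i(v')$ and $t\in I_v\cap I_{v'}$. Then $|I_v|<\beta_0\sigma_{v'}$, so (H1) gives $\Gamma(I_v)\subset v'$ and hence $c_0r_v\le2r_{v'}$. By symmetry, the two radii are comparable. Only boundedly many cells of comparable radii contain $\Gamma(t)$.

It follows that
$$\sum_{v\in\mathcal F'}\sigma_v\le\frac{2k}\beta\sum_{v\in\mathcal F'}|I_v|\le C\sum_i|F_i|\le CL.$$
This proves (17).

Both $L$ and $\sum_{v\in\mathcal F}\sigma_v$ are integrable. So (16) and the reverse Fatou lemma give
$$\limsup_{s\to\infty}\ \mathbb E\sum_{v\in\mathcal F}\sigma_v1_{A_v(s)}\le C_*,\tag{18}$$
with $C_*<\infty$ independent of $\mathcal F$.

### Step 3: the events $A_v$ have unbounded total weight

The event $A_v(s)$ involves $\sigma_v$, so (F4) does not apply directly. We remove this dependence by averaging over $\log s$.

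Let $\overline E_T$ be the set of $g$ such that $g\in E(e^u)$ for a set of $u\in[0,T]$ of measure at least $T/2$. By Markov's inequality, $\mathbb P[h\in\overline E_T]\ge1-12q=p_*$ for large $T$. Call $v$ *good* if $\hat h_v\in\overline E_T$.

Fix a $(32^{-J}/100)$-net of $\mathbb A_1$ with $O(2^{10J})$ points. Let $\mathcal F$ consist of the cells $v_{5j}(x)$, for $1\le j\le J$ and $x$ in the net. For each $x$, the events $\{v_{5j}(x)\text{ is good}\}$ satisfy the hypotheses of (F4). So, except with probability $O(2^{10J}e^{-10J})$,
$$\text{every point of }\mathbb A_1\text{ lies in }\tfrac14v\text{ for at least }J/2\text{ good cells }v\in\mathcal F.\tag{19}$$

Choose $c_1>0$ with $\mathbb P[D_h(\partial B_{1/4},\partial B_{1/2})\ge c_1]\ge3/4$. Take $J$ large, and then $T$ large depending on $J$. With probability at least $1/2$, all of the following hold:

- property (19);
- $\Gamma$ spends time at least $c_1$ in $\mathbb A_1$;
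- $|\log\sigma_v|\le T/4$ for all $v\in\mathcal F$.

Work on this event. If $v\in\mathcal F$ is good and $\Gamma$ meets $\frac14v$, then $A_v(e^u)$ holds for a set of $u\in[0,T]$ of measure at least $T/4$. Also, $D_{\hat h_v}$ is tame, so the geodesic $\Gamma$ spends time at most $\Lambda\sigma_v$ in $\frac14v$. Therefore
$$\frac1T\int_0^T\sum_{v\in\mathcal F}\sigma_v1_{A_v(e^u)}\,du\ \ge\ \frac1{4\Lambda}\sum_{v\in\mathcal F\text{ good}}\big|\{t:\Gamma(t)\in\tfrac14v\}\big|\ \ge\ \frac{c_1J}{8\Lambda}.$$

Take expectations and let $T\to\infty$. By (18), $c_1J/(16\Lambda)\le C_*$ for all large $J$, which is impossible.

Hence $\kappa_-=\kappa_+$. Proposition 8 now gives Theorem 1, with $\kappa_*=\kappa_\pm$. ∎

## 8. Proof of Theorem 2

The objects in Theorem 2 depend only on the field in a relatively compact open subset of the interior of $\mathsf R^*$. There, modulo constants, the law of $h^*$ is absolutely continuous with respect to that of $h$. The first assertion of the theorem is unaffected by adding a constant. So we may prove it with $h$ in place of $h^*$. Write $\mathsf R^\circ$ for the interior of $\mathsf R$.

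**Open and closed discs.** Almost surely, no circle has positive $\mu_h$-mass. Indeed, away from the diagonals, the measure $\mathbb E\mu_h^{\otimes4}$ is absolutely continuous, because the covariance of $h$ is locally bounded there. Concyclic quadruples form a Lebesgue-null set, and $\mu_h$ is nonatomic.

So each closed disc allowed in $\underline d_\delta$ lies in a concentric open disc of mass at most $\delta$. Conversely, put $s=\delta^{-1/d}+1$. For small $\delta$, the closure of any $h^s$-admissible disc centred in $\mathsf R$ is allowed in $\underline d_\delta$. By convexity, a chain of discs centred in $\mathsf R$ covers the polygonal path through their centres, and this path lies in $\mathsf R$.

**Equicontinuity.** Let $o$ be the centre of $\mathsf R$, and let $\vartheta$ be its inradius divided by its diameter. Given $x,y\in\mathsf R$, put
$$t=|x-y|/\operatorname{diam}\mathsf R,\qquad x'=x+t(o-x),\qquad y'=y+t(o-y).$$
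The segments $[x,x']$, $[x',y']$ and $[y',y]$ have length at most $|x-y|$, and their sets $W_\vartheta$ lie in $\mathsf R$. So Lemma 7 gives, uniformly on $\mathsf R$,
$$\delta^{1/d}\underline d_\delta(x,y)\le C|x-y|^\chi+o(1).$$
Thus a.s. every sequence $\delta\to0$ has a subsequence along which $\delta^{1/d}\underline d_\delta$ converges uniformly to a continuous pseudometric $\widetilde D$. By Theorem 1, $\widetilde D\ge\kappa_*D_h$, so $\widetilde D$ is a metric.

**Upper bound.** By Theorem 1, optimal chains between sufficiently close points of a compact subset of $\mathsf R^\circ$ eventually stay in $\mathsf R^\circ$. For such pairs, $\widetilde D\le\kappa_*D_h$. Summing along paths gives
$$\widetilde D\le\kappa_*D_h(\cdot,\cdot;\mathsf R^\circ)\quad\text{on }\mathsf R^\circ\times\mathsf R^\circ.$$

**Lower bound.** Let $U\supset\mathsf R$ be open. Choose $r>0$ such that $D_h=D_h(\cdot,\cdot;U)$ for pairs of points of $\mathsf R$ at distance at most $r$. For $x\neq y$, an optimal cover gives a path $P\subset\mathsf R$ with $n(P)\le\underline d_\delta(x,y)$, where $n$ uses the mass threshold $\delta$.

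Cut $P$ each time it reaches distance $r$ from the previous cut point. By Theorem 1 and the superadditivity of $n-1$, the number of pieces stays bounded as $\delta\to0$. Applying Theorem 1 to each piece gives
$$\widetilde D(x,y)\ge\kappa_*D_h(x,y;U).$$

**The bounds agree.** Let $U_t$ be the dilation of $\mathsf R^\circ$ by the factor $t$ about $o$. For fixed $x,y$, the function $t\mapsto D_h(x,y;U_t)$ is monotone. So a.s., for all but countably many $t$,
$$\lim_{t'\downarrow t}D_h(x,y;U_{t'})=D_h(x,y;U_t)$$
for all rational $x,y\in U_t$, and then for all $x,y\in U_t$ by continuity.

By scale invariance, the probability of this event does not depend on $t$. By Fubini's theorem it equals 1. Taking $t=1$ shows that $\widetilde D=\kappa_*D_h(\cdot,\cdot;\mathsf R^\circ)$ on $\mathsf R^\circ\times\mathsf R^\circ$. This determines $\widetilde D$ by continuity, and proves the first assertion.

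**The median.** Return to $h^*$, and let $\Delta\in(0,\infty)$ be the left–right distance of $D^{\mathsf R}$. Apply the Cameron–Martin theorem to a bump function that is constant near $\mathsf R$. By Weyl scaling, $\Delta$ and $c\Delta$ have equivalent laws for every $c>0$.

So the law of $\Delta$ charges every open interval in $(0,\infty)$, and it has a unique median $\mathfrak m$. The rescaled left–right distances converge a.s. to $\kappa_*\Delta$. Hence $\delta^{1/d}Q_\delta\to\kappa_*\mathfrak m$, which completes the proof. ∎
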